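\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
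\newcommand{\cY}{\mathcal Y}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fD}{\mathfrak D}
\newcommand{\tW}{\widetilde W}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\gl}{\operatorname{gl}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\vir}{\mathrm{vir}}

\begin{document}

\title{Quantum Kirwan surjectivity for orbifold quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety with a linearized action of a connected reductive group $G$, such that the quotient $\cX_0=[X^{ss}/G]$ is an orbifold. The classical Kirwan map misses every twisted sector of $\cX_0$. We prove that the linearized quantum Kirwan map, which counts affine vortices, is onto the whole Chen--Ruan quantum cohomology of $\cX_0$. This settles, for projective targets, the surjectivity conjecture of Nguyen--Woodward--Ziltener and Gonz\'alez--Woodward. We also determine the kernel. The orbifold quantum cohomology, with all its twisted sectors, is the space of sign-coinvariants of the extended affine Weyl group acting on the torus-equivariant quantum cohomology of $X$. No positivity of the first Chern class is assumed.
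\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statements of main theorems}

The symplectic vortex equations
\[
\bar\partial_A u=0,\qquad *F_A+\mu(u)=0
\]
of Cieliebak--Gaio--Salamon \cite{CGS} and Mundet i Riera \cite{Mu} couple a connection $A$ over a Riemann surface to a section $u$ of a bundle whose fibre is a Hamiltonian manifold $X$. If $0$ is a regular value of the moment map $\mu$, the reduction $\cX_0$ is an orbifold. Chen and Wang \cite{CW} showed that along a cylindrical end a vortex of finite energy converges to a point of the inertia orbifold $I\cX_0$. The invariants they propose therefore take insertions in the Chen--Ruan cohomology $H^*_{CR}(\cX_0)=H^*(I\cX_0)$, whereas the earlier vortex invariants \cite{CGMS} take insertions in the equivariant cohomology of $X$. Classically the two spaces are far apart. Kirwan's map \cite{Ki} is onto the untwisted sector, and it misses all the others.

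The expected link, with which \cite{CW} ends, is the quantum Kirwan map $\kappa$. It counts vortices on the complex plane, and their limits at infinity may lie in any sector. It was suggested by Salamon and Ziltener, following the adiabatic limit analysis of Gaio--Salamon (see \cite{GaS,Zi}), and was constructed by Woodward \cite{Wo} for projective $X$. Its linearizations are ring homomorphisms from the equivariant quantum cohomology of $X$ to the orbifold quantum cohomology of $\cX_0$. To compute the second ring from the first, one must know that they are surjective and find their kernels. Surjectivity was conjectured by Nguyen, Woodward and Ziltener \cite[Section 3]{NWZ}, and was posed again by Gonz\'alez and Woodward \cite[Section 1]{GW} as the weak form of quantum Kirwan surjectivity. For free actions it follows at once from Kirwan's theorem, so the conjecture is about twisted sectors. Gonz\'alez and Woodward proved it, and found the kernel, for a torus acting on a vector space.

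In this paper we solve both problems for every projective target and every connected reductive group. Throughout, $G$ is a connected complex reductive group, $X$ is a smooth projective $G$-variety, and $L$ is a $G$-linearized ample line bundle. We assume that the semistable locus $X^{ss}$ is non-empty and has finite stabilizers, and we put $\cX_0=[X^{ss}/G]$. This is the symplectic reduction of $X$ by a maximal compact subgroup. Cohomology has complex coefficients.

For a vector space $V$, let $V_\Lambda$ be the space of series $\sum_{e\in\Q}v_eq^e$, $v_e\in V$, with finitely many non-zero terms below each bound on $e$. Let $V_{\ge c}$ and $V_{>0}$ consist of the series with the indicated exponents. Thus $\Lambda=\C_\Lambda$ is the universal Novikov field. Set
\[
QH_G(X)=H_G^*(X)_\Lambda,\qquad QH_{CR}(\cX_0)=H^*_{CR}(\cX_0)_\Lambda .
\]
A curve on which $L$ has degree $e$ is counted with weight $q^e$. We fix a bulk parameter $\tau\in H_G^{\mathrm{even}}(X)_{>0}$, for instance $\tau=0$.

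In Section \ref{s:review} we review affine gauged maps, the algebraic form of vortices on the plane \cite{VW}, and prove a gluing formula. In Section \ref{s:shift} we extend the Seidel operators of a maximal torus $T\subset G$ to rational cocharacters. This gives isomorphisms $H_T^*(X^g)_\Lambda\cong QH_T(X)$ for the elements $g\in T$ of finite order. We also prove an energy inequality for these operators.

In Section \ref{s:twisted} we study affine gauged maps with an additional orbifold point of monodromy $g$. We prove that their moduli spaces are compact. We then use a Hecke modification and a degeneration to move the orbifold point onto a separate sphere. The outcome (Theorem \ref{t:comparison}) is that the count of these maps factors through the ordinary quantum Kirwan map. In Section \ref{s:surj} we show that the leading term of the same count is the classical Kirwan map of $X^g$, which is onto the sector of $g$. This proves the conjecture.

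\vspace{2mm}
\noindent{\bf Theorem A} (Theorem \ref{t:surj}). {\em The linearized quantum Kirwan map
\[
D_\tau\kappa:\big(QH_G(X),\star_\tau\big)\longrightarrow\big(QH_{CR}(\cX_0),\star_{\kappa(\tau)}\big)
\]
is surjective. Moreover, the image of $\kappa$ contains $\kappa(\tau)+H^{\mathrm{even}}(I\cX_0)_{\ge c}$ for some $c>0$.}
\vspace{2mm}

In Section \ref{s:kernel} we compute the kernel. Let $N$ be the cocharacter lattice of $T$, let $W$ be the Weyl group, and let $2\rho$ be the sum of the positive roots. The Seidel operators $S^\xi$, $\xi\in N$, and the group $W$ generate an action of $\tW=N\rtimes W$ on $QH_T(X)$. Let $\sgn$ be the sign character of $\tW$, and let $\pi:QH_T(X)\to QH_G(X)$ be integration over the flag variety.

\vspace{2mm}
\noindent{\bf Theorem B} (Theorem \ref{t:kernel}). {\em If $\xi_1,\dots,\xi_l$ is a basis of $N$, then
\[
\ker D_\tau\kappa=\sum_{i=1}^l\pi\Big(\big(S^{\xi_i}-(-1)^{2\rho(\xi_i)}\big)QH_T(X)\Big).
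\]
Equivalently, $D_\tau\kappa\circ\pi$ induces an isomorphism
\[
QH_T(X)\Big/\sum_{x\in\tW}\big(x-\sgn(x)\big)QH_T(X)\ \cong\ QH_{CR}(\cX_0).
\]}

The two theorems present the orbifold quantum cohomology ring by generators and relations in which no twisted sector appears. If $X$ is Fano and $L$ is anticanonical, one may set $q=1$. If in addition all twisted sectors have age at least one, the ring obtained is the small orbifold quantum cohomology (Corollary \ref{c:fano}).

\begin{remark}
Theorem A needs negative powers of $q$, since $D_\tau\kappa$ reduces to Kirwan's map at $q=0$. It also needs hypotheses on $X$ and $G$. Let $\Gamma$ be a non-trivial finite group, and take $X=G/\Gamma$, or take $G=\Gamma$ and $X$ a point. Then $H_G^*(X)=\C$, while $H^*_{CR}(B\Gamma)$ has dimension at least two.
\end{remark}

We remark that Theorem B has the shape predicted by Teleman's quantum GIT conjecture \cite{Te}, with the affine Weyl group in place of the algebra $H_*^G(\Omega G)$; see also \cite{Ir2}. Pomerleano and Teleman \cite{PT} outline a Floer-theoretic proof of that conjecture under a strong monotonicity assumption. For orbifold quotients their statement is additive. Their statements for non-monotone $X$ are conditional, and they leave the relation with Woodward's map open. Their picture of the Floer groups of the elements $g\in G$ as a local system over $G$ motivates Section \ref{s:shift}. The use of the Kirwan maps of the fixed loci $X^g$ to reach twisted sectors is due, for tori, to Goldin, Holm and Knutson \cite{GHK}. From the theory of gauged maps we use only Theorem \ref{t:woodward} below.

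\section{Review of affine gauged maps}\label{s:review}

Replacing $L$ by a power only rescales $q$, so we assume that $L$ is very ample. Twisted curves \cite{AV,Ol} are balanced and have genus zero. All stacks below have affine stabilizers. We use the virtual pull-backs of \cite{Ma}, which commute with flat pull-back, finite push-forward and Gysin maps, and are functorial for compatible obstruction theories.

\subsection{Stable sections}

Let $C$ be a marked twisted curve. A \emph{contraction} onto $C$ is a representable morphism $f:\hat C\to C$ from a twisted curve, of degree one over every component of $C$. The curve $\hat C$ carries a marking $\hat p$ mapping isomorphically to $p$ for each marking $p$ of $C$, and $n$ further untwisted markings, called \emph{free}.

Each component of $C$ is the isomorphic image of one \emph{main} component of $\hat C$. The other components form trees over finitely many points. Over a node of $C$ a chain joins the two main components, and over a marking $p$ a chain joins the main component to $\hat p$. Suppose the node or marking has order $m$, and pull back to its standard $\mu_m$-chart. The fibre of $f$ becomes a $\mu_m$-cover which is totally branched at the ends and nodes of the chain, and is unbranched elsewhere. It is again a tree of rational curves. Hence the nodes of the chain have order $m$, and
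\begin{equation}\label{e:rational}
\cO_C\cong Rf_*\cO_{\hat C}.
\end{equation}

For a family $\cC\to S$, let $\fD_n(\cC)$ be the stack of contractions onto its fibres. The untwisted form of the next two statements is standard; see \cite{Be,Co}.

\begin{lemma}\label{l:contraction}
The map $\fD_n(\cC)\to S$ is flat of relative dimension $n$. The open substack where $f$ is an isomorphism is dense in every fibre.
\end{lemma}

\begin{proof}
We may take for $S$ the stack of all marked twisted curves. By \eqref{e:rational}, a deformation $\hat C_A$ of $\hat C$ over an Artin ring extends uniquely to a deformation of $f$, whose target has structure sheaf $f_*\cO_{\hat C_A}$. So $\fD_n$ is \'etale over the stack of the curves $\hat C$. In particular it is smooth, and the smoothing parameters $t_{\hat y}$ of the nodes of $\hat C$, taken on orbifold charts, are part of a coordinate system.

A node $y$ of $C$ persists in a nearby curve exactly when some node $\hat y$ of its chain persists. At a general point of $\{t_{\hat y}=0\}$ no component is contracted. There $f$ is an isomorphism and $t_y$ vanishes to first order. Hence $t_y$ is a unit times the product of the $t_{\hat y}$ along the chain. The remaining deformations of $C$ move special points on its components, and they lift by moving the same points on the main components. So in suitable coordinates the map is a product of a smooth projection and maps $(t_1,\dots,t_k)\mapsto t_1\cdots t_k$. Such a map is flat. At a general point of any component of a fibre, $\hat C$ has one node over each node of $C$ and no others, so $f$ is an isomorphism.
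\end{proof}

Let $P$ be a $G$-bundle on $\cC$, with associated bundles $P(X)$ and $P(L)$. A \emph{stable section} is a contraction together with a section $u$ of $f^*P(X)$, such that $\hat C\to P(X)$ is a twisted stable map. Its \emph{energy} is
\[
E(u)=\deg u^*P(L)\in\Q .
\]
A contracted component has non-negative energy. If the energy is zero, the component has at least three special points. Let $\cK_{n,e}(\cC,P)$ be the stack of stable sections of energy $e$ with $n$ free markings. It is closed in a stack of twisted stable maps. By \cite[Theorem 1.4.1]{AV}, for fixed $n$ and bounded $e$ the union of these stacks is proper and of Deligne--Mumford type over $S$.

The derived push-forward of $u^*T_{P(X)/\cC}$ from $\hat C$ gives a perfect obstruction theory relative to $\fD_n(\cC)$. If $S$ is pure-dimensional, $[\cK_{n,e}]^\vir$ denotes the virtual pull-back of $[\fD_n(\cC)]$. The free markings give maps $\ev_i$ to $[X/G]$. For $\cK=\bigsqcup\cK_{n,e}$, and likewise for its open substacks, we write
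\[
[\cK]^\tau=\sum_{n,e}\frac{q^e}{n!}\ \prod_{i=1}^n\ev_i^*\tau\cap[\cK_{n,e}]^\vir .
\]
Suppose a marking $p$ of $\cC$ is identified with $S\times B\mu_m$. Then $\mu_m$ acts on the fibre of $P(X)$ at $p$. The fixed locus $Z_p$ is smooth and proper over $S$, and evaluation at $\hat p$ is a map $\ev_p:\cK\to Z_p$.

\begin{proposition}\label{p:gluing}
\begin{enumerate}
\item The class $[\cK]^\tau$ is compatible with flat base change. If $S=S_0\times\bA^1$, it is compatible with Gysin restriction to each $S_0\times\{t\}$.
\item Let $\cC$ be obtained by gluing $\cC'$ and $\cC''$ along a marking $p\cong S\times B\mu_m$, and let $\cK',\cK''$ be the stacks of stable sections over the two pieces. Then gluing is a finite map $\gl:\cK'\times_{Z_p}\cK''\to\cK$, and
\[
[\cK]^\tau=\gl_*\Delta^![\cK'\times_S\cK'']^\tau ,
\]
where $\Delta$ is the diagonal of $Z_p$ over $S$, and the right side is symmetrized in the free markings.
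\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from the flatness in Lemma \ref{l:contraction}. For (2), consider
\[
\bigsqcup\ \fD_{n'}(\cC')\times_S\fD_{n''}(\cC'')\longrightarrow\fD_n(\cC),
\]
where the union is over the distributions of the free markings. By the uniqueness in the proof of Lemma \ref{l:contraction}, the source classifies contractions with a chosen node in the chain over $p$. So the map is representable and finite. It identifies the loci where the contractions are isomorphisms, and these are dense on both sides. Hence it sends the fundamental class to the fundamental class. Its base change to $\cK$ is $\gl$. Finally, the normalization sequence at the chosen node shows that the obstruction theory pulled back from $\cK$ and that of $\cK'\times_S\cK''$ differ by the $\mu_m$-invariant part of the vertical tangent space, which is $T_{Z_p/S}$. They are thus compatible over $\Delta$, as in \cite{Be} and \cite[Section 5.3]{AGV}. The formula follows from the properties of virtual pull-back.
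\end{proof}

No factor of $m$ appears in this formula, because the gerbe at the node and its gluing are part of the given curve $\cC$.

\subsection{Affine gauged maps and the quantum Kirwan map}

A \emph{scaled curve} is a twisted curve $C$ with one marking $z_\infty$ and a section $v$ of $\omega^{-1}(-2z_\infty)$ on the coarse curve. We regard $v$ as a vector field and write $C^\infty$ for its zero set. Root the dual tree of $C$ at $z_\infty$, and count an irreducible curve as a leaf. For degree reasons $v$ vanishes on all components other than the leaves. On a leaf it is zero or generates the translations of an affine line. So $C^\infty$ contains $z_\infty$ and all nodes, and it meets every component.

The bundle $\omega^{-1}(-2z_\infty)$ has Euler characteristic one, and on a curve with $k\ge1$ nodes it has at most $k$ independent sections. It follows that smooth curves are dense in the stack of scaled curves, which has pure dimension $-1$.

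\begin{definition}\label{d:admissible}
Consider a scaled curve, a $G$-bundle $P$ on it, and a stable section $(f,u)$. A point of $C$ is \emph{regular} if $f$ is an isomorphism near it and no free marking lies over it. The section is \emph{admissible} if the following hold.
\begin{itemize}
\item[(A1)] The points of $C^\infty$ are regular, and $u$ maps $C^\infty$ representably to $\cX_0\subset[X/G]$.
\item[(A2)] A component of $C$ which consists of regular points and has energy zero has at least three special points.
\end{itemize}
An \emph{affine gauged map} is a scaled curve with a $G$-bundle and an admissible stable section. We write $\cM=\bigsqcup\cM_{n,e}$ for their stack.
\end{definition}

\begin{lemma}\label{l:positive}
Let $D$ be a smooth twisted curve and let $D\to[X/G]$ be a map whose image meets $\cX_0$. Its energy is non-negative. If the energy is zero, then $D$ maps into $\cX_0$ and is contracted in the coarse space.
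\end{lemma}

\begin{proof}
Some invariant section $s$ of a power of $L$ pulls back to a non-zero section on $D$. If the degree is zero, this section vanishes nowhere. Then $D$ maps to $[\{s\neq0\}/G]$, whose coarse space is affine.
\end{proof}

Condition (A1) is open. Given (A1) and Lemma \ref{l:positive}, condition (A2) is open for the same reason as the stability of maps. So $\cM$ is an open substack of a stack of stable sections, and it has a virtual class.

This is Woodward's stack $\overline{\cM}{}^G_{n,1}(\bA,X)$. His curve is $\hat C$, and his scaling is the one-form $f^*(v^{-1})$. The map $f$ contracts the components of zero scaling, on which he requires the bundle to be trivial. His obstruction theory comes from the tangent complex of $[X/G]$, relative to the stack of curves. It gives the same virtual class, because the stack of $G$-bundles is smooth over the stack of curves and accounts for the adjoint term of that complex.

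Evaluation at $z_\infty$ is a map $\partial_\infty$ to the rigidified inertia stack of $\cX_0$, whose cohomology we identify with $H^*_{CR}(\cX_0)$ by pull-back. As in the definition of the quantum product in \cite{AGV}, let $\partial_{\infty!}$ be push-forward by $\partial_\infty$, followed by inversion of sectors and by multiplication by the order of the sector. Another normalization of the sectors would affect neither surjectivity nor the kernel.

\begin{theorem}[{\cite[Theorem 1.1]{GSW}, \cite[Part I, Theorem 1.3]{Wo}}]\label{t:woodward}
\begin{enumerate}
\item For all $n$ and $e_0$, the stack $\bigsqcup_{e\le e_0}\cM_{n,e}$ is proper and Deligne--Mumford.
\item The differential of the quantum Kirwan map $\kappa(\tau)=\partial_{\infty!}[\cM]^\tau$ is a ring homomorphism from $(QH_G(X),\star_\tau)$ to $(QH_{CR}(\cX_0),\star_{\kappa(\tau)})$.
\end{enumerate}
\end{theorem}

In \cite{Wo} the parameter $\tau$ is formal. Energies are non-negative and $\cM_{0,0}$ is empty, so for our $\tau$ all series converge and $\kappa(\tau)$ involves only positive powers of $q$. Part (2) is needed only to interpret our results as statements about rings.

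\section{Seidel operators for rational cocharacters}\label{s:shift}

For $\lambda\in N_\Q$, let $g_\lambda=\exp(2\pi i\lambda)\in T$. Write $m_\lambda$ for its order and $X^\lambda$ for its fixed locus.

\subsection{The operators and their composition}

For $\lambda,\nu\in N_\Q$, let $\bF_{\nu,\lambda}$ be $\bP^1$ with markings of order $m_\lambda$ at $0$ and $m_\nu$ at $\infty$. On it consider the $T$-bundle
\[
P_{\nu,\lambda}=\cO(\lambda[0]-\nu[\infty]).
\]
This means that the line bundle associated with a character $\chi$ is $\cO(\chi(\lambda)[0]-\chi(\nu)[\infty])$, where $[0]$ and $[\infty]$ are the divisors of degree one pulled back from $\bP^1$. Its monodromies are $g_\lambda$ at $0$ and $g_\nu^{-1}$ at $\infty$. The torus acts on the bundle, so we regard it as a family over $S=BT$, and we use the same symbol for the induced $G$-bundle. The stack $\cK$ of stable sections has evaluation maps $\ev_0$ to $[X^\lambda/T]$ and $\ev_\infty$ to $[X^\nu/T]$. Define
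\[
S_{\nu,\lambda}:H_T^*(X^\lambda)_\Lambda\longrightarrow H_T^*(X^\nu)_\Lambda,\qquad
S_{\nu,\lambda}(a)=\ev_{\infty*}\big(\ev_0^*a\cap[\cK]^\tau\big).
\]
The series converges, since energies are bounded below by Proposition \ref{p:energy}(1).

For $\xi\in N$, the operator $S^\xi=S_{0,\xi}$ on $QH_T(X)$ is the equivariant Seidel operator \cite{Se,Ir1}, normalized by the linearization of $L$. In general $S_{\nu,\lambda}$ plays the role of the Floer continuation map between two components of the moment map. Seidel elements of orbifold targets were studied in \cite{TsW}.

The group $\tW=N\rtimes W$ acts on $N_\Q$ by affine maps. For $x\in\tW$ we write $\bar x$ for its image in $W$. It induces an isomorphism $H_T^*(X^\lambda)\to H_T^*(X^{x\lambda})$.

\begin{proposition}\label{p:composition}
For $\eta,\nu,\lambda\in N_\Q$ and $x\in\tW$,
\[
S_{\eta,\nu}S_{\nu,\lambda}=S_{\eta,\lambda},\qquad S_{\lambda,\lambda}=\id,\qquad
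S_{x\nu,x\lambda}\,\bar x=\bar x\,S_{\nu,\lambda}.
\]
\end{proposition}

\begin{proof}
Put $m=m_\nu$, and take the closure of $\{z_2=t^mz_1\}$ in $\bP^1\times\bP^1\times\bA^1$. Its fibre at $t=0$ has a node at $(z_1,z_2)=(\infty,0)$. Near the node, replace the surface by $[\{y_1y_2=t\}/\mu_m]$, where $z_1^{-1}=y_1^m$ and $z_2=y_2^m$. Take roots of orders $m_\lambda$ and $m_\eta$ along the sections $0=(0,0)$ and $\infty=(\infty,\infty)$. We obtain a family of twisted curves over $\bA^1$. The components $\cC'=\{z_1=\infty\}$ and $\cC''=\{z_2=0\}$ of its central fibre, with their reduced structure, are Cartier divisors, and $\cO(\cC'+\cC'')$ is trivial. The $T$-bundle
\[
\cO(\lambda[0]-\eta[\infty]+m\nu\,\cC'')
\]
restricts to $P_{\eta,\lambda}$ at $t=1$, to $P_{\eta,\nu}$ on $\cC'$, and to $P_{\nu,\lambda}$ on $\cC''$. Proposition \ref{p:gluing} gives the first identity.

By Proposition \ref{p:energy}(1), stable sections of $P_{\lambda,\lambda}(X)$ have non-negative energy. Those with $n=0$ and energy zero become constant on the cover $\bP^1\to[\bP^1/\mu_{m_\lambda}]=\bF_{\lambda,\lambda}$. They are unobstructed and form a copy of $X^\lambda$. So $S_{\lambda,\lambda}$ is the identity plus positive powers of $q$. It is invertible and idempotent, and therefore equals the identity.

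Translating $\nu$ and $\lambda$ by an element of $N$ does not change $P_{\nu,\lambda}$, because $[0]$ and $[\infty]$ are linearly equivalent. Equivariance under $W$ holds because $L$ and $\tau$ are $G$-equivariant.
\end{proof}

Put $\Phi_\lambda=S_{0,\lambda}$. This is an isomorphism $H_T^*(X^\lambda)_\Lambda\to QH_T(X)$. By the proposition, $(\xi,w)\mapsto S^\xi w$ is an action of $\tW$ on $QH_T(X)$ (compare \cite{GMP}), and
\begin{equation}\label{e:equivariance}
x\,\Phi_\lambda=\Phi_{x\lambda}\,\bar x\qquad(x\in\tW).
\end{equation}

\subsection{An energy inequality}

Choose a basis $s_j$ of $H^0(X,L)$ consisting of $T$-eigenvectors, with weights $\chi_j$. The differences $\chi_i-\chi_j$ span $N_\Q^*$, since no subtorus of positive dimension acts trivially on $X$. Hence the hyperplanes
\[
\{\chi_i-\chi_j=k\},\qquad \chi_i\ne\chi_j,\quad k\in\Z,
\]
divide $N_\R$ into relatively open bounded rational polytopes. We call these \emph{faces}, and call the zero-dimensional ones \emph{vertices}. The decomposition is $\tW$-invariant, $0$ is a vertex, and there are finitely many vertices modulo $N$.

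\begin{lemma}\label{l:faces}
Let $Z$ be a connected component of $X^\lambda$, and let $J(Z)=\{j: s_j|_Z\neq0\}$. For $i,j\in J(Z)$, the function $\chi_i-\chi_j$ is constant on the face containing $\lambda$. If $Z$ meets $X^{ss}$, then $\lambda$ is a vertex.
\end{lemma}

\begin{proof}
For $j\in J(Z)$ the element $g_\lambda$ acts on $L|_Z$ by $\exp(2\pi i\chi_j(\lambda))$. So $(\chi_i-\chi_j)(\lambda)\in\Z$, which gives the first claim. A cocharacter parallel to the face therefore fixes $Z$ pointwise, which gives the second.
\end{proof}

\begin{proposition}\label{p:energy}
Let $u$ be a stable section of $P_{\nu,\lambda}(X)$.
\begin{enumerate}
\item $E(u)\ge\min_j\chi_j(\lambda-\nu)$.
\item Suppose that $\lambda$ and $\nu$ lie in the closure of one face. If $s_i$ does not vanish at $\ev_0(u)$, then $E(u)\ge\chi_i(\lambda-\nu)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $y\in X^\lambda$ be the value of the main component at $0$, and choose $j$ with $s_j(y)\ne0$. On the main component, $s_j$ gives a non-zero section of $u^*P_{\nu,\lambda}(L)\otimes\cO(-\chi_j(\lambda)[0]+\chi_j(\nu)[\infty])$. So, if $b\ge0$ is the energy of the tree over $0$,
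\begin{equation}\label{e:main}
E(u)\ge\chi_j(\lambda-\nu)+b .
\end{equation}
This proves (1).

If $b=0$, then $y=\ev_0(u)$, and (2) follows by taking $j=i$. Suppose $b>0$. The degree of a line bundle on a twisted curve is congruent modulo $\Z$ to the sum of its ages at the markings. On the tree over $0$, the age of $L$ is congruent to $\chi_i(\lambda)$ at $\hat 0$ and to $-\chi_j(\lambda)$ at the attaching node. Hence $b=\phi(\lambda)$ for an affine function $\phi=\chi_i-\chi_j-k$ with $k\in\Z$. Such a function does not change sign on a closed face, so $\phi(\nu)\ge0$. Now \eqref{e:main} gives
\[
E(u)\ge\chi_j(\lambda-\nu)+\phi(\lambda)=\chi_i(\lambda-\nu)+\phi(\nu)\ge\chi_i(\lambda-\nu).\qedhere
\]
\end{proof}

\section{Affine gauged maps with a twisted marking}\label{s:twisted}

Fix a Borel subgroup $B\supset T$, and let
\[
A=\{\eta\in N_\R:\ 0<\alpha(\eta)<1\text{ for all positive roots }\alpha\}
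\]
be the fundamental alcove. Every $\tW$-orbit meets $\bar A$. In this section $\lambda$ is a rational point of $\bar A$, and $m=m_\lambda$. We write $G_\lambda$ for the centralizer of $g_\lambda$, which need not be connected.

\subsection{The moduli space and Hecke modifications}

Let $C\to S$ be a family of twisted curves, and let $p$ be a smooth untwisted section with trivialized normal bundle. Write $C\langle p\rangle$ for the $m$-th root stack along $p$. Its gerbe over $p$ is then identified with $S\times B\mu_m$. A $G$-bundle on $C\langle p\rangle$ has \emph{monodromy $g_\lambda$} if $e^{2\pi i/m}$ acts on its fibres at $p$ by conjugates of $g_\lambda$. The frames in which it acts by $g_\lambda$ itself form a $G_\lambda$-bundle on $S$.

\begin{definition}
A point of the stack $\cN^\lambda=\bigsqcup\cN^\lambda_{n,e}$ consists of a scaled curve $C$, a second marking $p\notin C^\infty$, a $G$-bundle on $C\langle p\rangle$ with monodromy $g_\lambda$, and an admissible stable section. Here the normal bundle of $p$ is trivialized by $v(p)$, and in Definition \ref{d:admissible} the point $p$ is declared not to be regular.
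\end{definition}

This stack depends only on $g_\lambda$. It has a virtual class, a map $\partial_\infty$, and an evaluation map $\ev_p$ to $[X^\lambda/G_\lambda]$. If $g_\lambda=1$, then $\cN^\lambda_{n,e}=\cM_{n+1,e}$.

For a root $\alpha$, put $\epsilon_\alpha=0$ if $\alpha>0$ and $\epsilon_\alpha=1$ if $\alpha<0$. Then $0\le\alpha(\lambda)+\epsilon_\alpha\le1$. The roots of $G_\lambda$ are those with $\alpha(\lambda)\in\Z$. Among them, the ones that are positive on $A-\lambda$ form the set
\[
R_\lambda^+=\{\alpha:\ \alpha(\lambda)+\epsilon_\alpha=0\}.
\]
Let $B_\lambda\supset T$ be the corresponding Borel subgroup of the identity component of $G_\lambda$. The next lemma is a form of the correspondence between parabolic bundles and orbifold bundles \cite{TeW,BS}.

\begin{lemma}\label{l:hecke}
There is an equivalence, compatible with base change and equal to the identity away from $p$, between
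\begin{enumerate}
\item $G$-bundles $P$ on $C$ with a reduction $\beta$ to $B$ along $p$, and
\item $G$-bundles $P^\lambda$ on $C\langle p\rangle$ with monodromy $g_\lambda$, with a reduction to $B_\lambda$ of their $G_\lambda$-bundle at $p$.
\end{enumerate}
It takes the trivial bundle with its standard reduction to the bundle induced from $\cO(\lambda[p])$, compatibly with the actions of $T$ on both.
\end{lemma}

\begin{proof}
\'Etale locally on $C$, every object is isomorphic to the standard one named in the statement. For (2) this holds because $G$ is smooth and $\mu_m$ is linearly reductive, so that equivariant frames along $p$ extend. The two standard objects agree away from $p$. It therefore suffices to show that they have the same local automorphisms.

Let $z=w^m$ be a coordinate at $p$. The automorphisms in (1) are the maps $\gamma(z)$ to $G$ with $\gamma(0)\in B$. Those in (2) are the maps $\varphi(w)$ to $G$ with $\varphi(0)\in B_\lambda$ and $\varphi(\zeta w)=\zeta^{m\lambda}\varphi(w)\zeta^{-m\lambda}$ for $\zeta\in\mu_m$. Away from $p$ they are related by $\varphi=w^{m\lambda}\gamma\, w^{-m\lambda}$. Both $B$ and $B_\lambda$ lie in the big cell, so near $p$ we may compare coordinates in the big cell.

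The $T$-coordinate is unchanged. The $\alpha$-coordinate of $\gamma$ is an arbitrary element of $z^{\epsilon_\alpha}\cO_C$, and conjugation turns it into an arbitrary element of $z^{\alpha(\lambda)+\epsilon_\alpha}\cO_C$. The exponent is zero for $\alpha\in R_\lambda^+$. For the other roots it is the least positive number congruent to $\alpha(\lambda)$ modulo $\Z$. These are exactly the conditions on the $\alpha$-coordinate of $\varphi$.
\end{proof}

\subsection{A degeneration and its compactness}

Let $\fB$ be the stack of tuples $(C,p,P,\beta)$, where $C$ is a scaled curve, $p\notin C^\infty$, and $P$ is a $G$-bundle on $C$ with a reduction $\beta$ to $B$ at $p$. Over $\fB\times\bA^1$, blow up $C\times\bA^1$ along $p\times\{0\}$. Let $\tilde p$ be the proper transform of $p\times\bA^1$. Its normal bundle is trivialized by $t\,v(p)$. Pull back $P$ and $\beta$, and apply Lemma \ref{l:hecke} along $\tilde p$. This gives a family of twisted curves $\cC$, marked by $z_\infty$ and $\tilde p$, with a $G$-bundle $P^\lambda$. Its fibres are as follows.
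\begin{itemize}
\item At $t=1$ the curve is $C\langle p\rangle$, and the bundle is the modification of $(P,\beta)$. The other fibres with $t\ne0$ are isomorphic to this one.
\item At $t=0$ the curve is $C\cup\bF_{0,\lambda}$, with $p$ glued to $\infty$. On $C$ the bundle is $P$. By Lemma \ref{l:hecke} the group $B$ acts on the $G$-bundle $P_{0,\lambda}$, extending the action of $T$. On $\bF_{0,\lambda}$ the bundle is the twist of $P_{0,\lambda}$ by the $B$-bundle $\beta$.
\end{itemize}

Every fibre contains $C\setminus p$, with the bundle $P$. So the regular points of $C\setminus p$ are defined for a stable section of $P^\lambda(X)$, and so is admissibility, with $p$ again declared not regular. Let $\cY\subset\cK(\cC,P^\lambda)$ be the open substack of admissible sections. By Lemma \ref{l:hecke}, its fibre $\cY_1$ at $t=1$ is a fibre bundle over $\cN^\lambda$ with fibre $G_\lambda/B_\lambda$.

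\begin{theorem}\label{t:compact}
For all $n$ and $e_0$, the stack $\bigsqcup_{e\le e_0}\cY_{n,e}$ is Deligne--Mumford and proper over $\bA^1$. The stack $\bigsqcup_{e\le e_0}\cN^\lambda_{n,e}$ is Deligne--Mumford and proper.
\end{theorem}

\begin{proof}
{\bf Step 1.} (The underlying affine gauged map.) Let $w$ be a point of $\cY$ over a field $F$, lying over $(b,t)\in\fB\times\bA^1$. After a finite extension of $F$, its non-regular points are distinct rational points $y_1=p,y_2,\dots,y_k$ of $C\setminus C^\infty$. Away from them, $w$ is a section of $P(X)$. Since $X$ is projective and the $y_i$ are smooth untwisted points, it extends to a section $u'$ over $C$. With the $y_i$ as markings, $u'$ is a stable section $w'$ which has the same regular points as $w$. So $w'$ is a point of $\cM$.

{\bf Step 2.} (The valuative criterion.) Let $F$ be the fraction field of a discrete valuation ring $R$, and let $t\in R$. We allow finite extensions of $R$ without comment. Let $b_R=(C_R,p,P_R,\beta)$ be any extension of $b$ over $R$. Stacks of stable sections are proper over their base, so $w$ and $w'$ have unique extensions $w_R$ and $w_R'$ as stable sections over $b_R$. We claim that $w_R$ is admissible if and only if $w'_R$ is.

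Let $U\subset C_R$ be the largest open set, disjoint from the closures of the $y_i$, over which $u'$ extends to a section of $P_R(X)$. It is enough to show that $U$ is the regular locus of both extensions, since admissibility depends only on the regular locus and the section over it.

Consider either extension. Its regular locus is open and misses the $y_i$, so it is contained in $U$. Conversely, no marking other than $z_\infty$ lies over $U$. Over $U$ the map to $P_R(X)$ equals $u'\circ f$ on the generic fibre, and hence everywhere, by flatness. A fibre of $f$ of positive dimension over $U$ would thus be a tree on which the map is constant, and which has at most two attaching points and markings in total. Such a tree has an unstable component. So $f$ is finite over $U$, and by \eqref{e:rational} it is an isomorphism there. This proves the claim.

The reduction $\beta$ extends uniquely over $R$, because $G/B$ is proper. By the claim, extending $w$ to an $R$-point of $\cY$ is therefore equivalent to extending $w'$ to an $R$-point of $\cM$, and the same holds for isomorphisms between extensions. By Theorem \ref{t:woodward}(1), an extension exists and is unique.

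{\bf Step 3.} (Boundedness.) Put $c=\max_j|\chi_j(\lambda)|$, and let $w$ be a geometric point of $\cY_{n,e}$. Suppose first that $t=0$. Then $w$ consists of $u'$, some contracted components, and a section over $\bF_{0,\lambda}$. The last has energy at least $-c$ by Proposition \ref{p:energy}(1), and $E(u')\ge0$ by Lemma \ref{l:positive}. Each of $y_2,\dots,y_k$ carries a free marking or a tree of energy at least $1$. Hence
\[
E(u')\le e+c,\qquad k\le n+1+e+c .
\]
If $t\neq0$, spread $w$ out constantly over $\bA^1\setminus0$ and take its limit at $0$ as a stable section, with $b$ fixed. This changes neither $e$ nor $w'$, so the same bounds hold. By Theorem \ref{t:woodward}(1), the points $b$ that occur for $e\le e_0$ lie in an open substack of $\fB$ of finite type. So $\bigsqcup_{e\le e_0}\cY_{n,e}$ is of finite type.

{\bf Step 4.} (Conclusion.) By Steps 2 and 3 this stack is proper over $\bA^1$. The map $\cY_1\to\cN^\lambda$ is smooth, proper and surjective, so $\bigsqcup_{e\le e_0}\cN^\lambda_{n,e}$ is proper as well. The stabilizers of both stacks are proper and affine, hence finite. In characteristic zero this makes the stacks Deligne--Mumford.
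\end{proof}

\subsection{The comparison formula}

By Theorem \ref{t:compact} we can define
\[
\kappa_\lambda:H^*_{G_\lambda}(X^\lambda)_\Lambda\longrightarrow QH_{CR}(\cX_0),\qquad
\kappa_\lambda(a)=\partial_{\infty!}\big(\ev_p^*a\cap[\cN^\lambda]^\tau\big).
\]
If $g_\lambda=1$, then $\kappa_\lambda=D_\tau\kappa$. Let
\[
\pi_\lambda:H_T^*(X^\lambda)=H^*_{B_\lambda}(X^\lambda)\longrightarrow H^*_{G_\lambda}(X^\lambda)
\]
be integration over $G_\lambda/B_\lambda$. Put $\pi=\pi_0$ and $\Psi=D_\tau\kappa\circ\pi$.

\begin{theorem}\label{t:comparison}
For every rational $\lambda\in\bar A$ we have $\Psi\circ\Phi_\lambda=\kappa_\lambda\circ\pi_\lambda$.
\end{theorem}

\begin{proof}
By Lemma \ref{l:hecke}, evaluation at $\tilde p$ maps $\cY$ to $[X^\lambda/B_\lambda]$. For $a\in H_T^*(X^\lambda)$ consider
\[
\partial_{\infty!}\big(\ev_{\tilde p}^*a\cap[\cY_t]^\tau\big).
\]
By Theorem \ref{t:compact} and Proposition \ref{p:gluing}(1), this class does not depend on $t$.

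At $t=1$, the stack $\cY_1$ is the base change of $\cN^\lambda$ along the smooth proper map $[X^\lambda/B_\lambda]\to[X^\lambda/G_\lambda]$, and its virtual class is the pull-back. So the class equals $\kappa_\lambda\pi_\lambda(a)$.

At $t=0$ we apply Proposition \ref{p:gluing}(2) with $\cC'=C$ and $\cC''=\bF_{0,\lambda}$. Admissibility is a condition on $\cK'$ alone, and the admissible part of $\cK'$ is $\cN^0\times_{BG}BB$. The stack $\cK''$ is the fibre bundle associated with $\beta$ whose fibre is the stack of stable sections of $P_{0,\lambda}(X)$. Its obstruction theory and its evaluation maps are associated with the $B$-equivariant ones on this fibre. Equivariant cohomology for $B$ and for $T$ agree. So integration over $\cK''$ replaces the insertion $a$ at $\tilde p$ by the insertion $S_{0,\lambda}(a)\in H_B^*(X)_\Lambda$ at $p$. Integrating next over $G/B$, and then over $\cN^0$, we obtain $D_\tau\kappa\,\pi\,\Phi_\lambda(a)$.
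\end{proof}

\section{Surjectivity of the quantum Kirwan map}\label{s:surj}

The sector of $I\cX_0$ labelled by the conjugacy class of $g_\lambda$ is $\cX_0^\lambda=[(X^\lambda\cap X^{ss})/G_\lambda]$. It may be empty. Let $\res_\lambda:H^*_{G_\lambda}(X^\lambda)\to H^*(\cX_0^\lambda)$ be the restriction map.

\subsection{The classical map to a twisted sector}

For $x\in\tW$, let $\ell(x)$ be the number of hyperplanes $\{\alpha=k\}$, with $\alpha$ a positive root and $k\in\Z$, that separate $A$ from $xA$. The sign character is $\sgn(x)=(-1)^{\ell(x)}$. On a translation $\xi\in N$ it equals $(-1)^{2\rho(\xi)}$. Let $\tW_\lambda$ be the stabilizer of $\lambda$. For $\xi\in N$ put
\[
X_\xi=\{y\in X:\ s_j(y)=0\text{ whenever }\chi_j(\xi)\le0\}.
\]
These are the points destabilized by $\xi$. A class on $X^\lambda$ is \emph{supported on $X_\xi$} if it vanishes on $X^\lambda\setminus X_\xi$.

The next lemma adapts the classical description of the Kirwan map (compare \cite{Ki,ToW,GHK}). Its second part is needed only in Section \ref{s:kernel}.

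\begin{lemma}\label{l:classical}
Let $\lambda\in\bar A$ be rational, and put $k_\lambda=\res_\lambda\circ\pi_\lambda$.
\begin{enumerate}
\item The maps $\pi_\lambda$ and $k_\lambda$ are surjective, and $\pi_\lambda\bar x=\sgn(x)\pi_\lambda$ for $x\in\tW_\lambda$.
\item There is a finite set $\Xi_\lambda\subset N$ such that $\ker k_\lambda$ is contained in the span of the classes $\bar xa-\sgn(x)a$, $x\in\tW_\lambda$, and the classes supported on $X_\xi$, $\xi\in\Xi_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $x\mapsto\bar x$ identifies $\tW_\lambda$ with $N_{G_\lambda}(T)/T$, and $H^*_{G_\lambda}(X^\lambda)$ is the invariant part of $H_T^*(X^\lambda)$. Let $\Delta_\lambda=\prod_{\alpha\in R_\lambda^+}(-\alpha)$. For $x\in\tW_\lambda$, the hyperplanes separating $A$ from $xA$ all pass through $\lambda$, and they correspond to the roots in $R^+_\lambda\setminus\bar xR_\lambda^+$. So $\bar x\Delta_\lambda=\sgn(x)\Delta_\lambda$. The module $H_T^*(X^\lambda)$ is free over $H^*_T(\mathrm{pt})$, and localization on $G_\lambda/B_\lambda$ gives
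\[
\pi_\lambda(a)=\Delta_\lambda^{-1}\sum_{x\in\tW_\lambda}\sgn(x)\,\bar xa .
\]
Hence $\pi_\lambda\bar x=\sgn(x)\pi_\lambda$, and $\ker\pi_\lambda$ is spanned by the classes $\bar xa-\sgn(x)a$. For invariant $a$ we get $\pi_\lambda(\Delta_\lambda a)=|\tW_\lambda|\,a$, so $\pi_\lambda$ is onto.

Next, $X^\lambda\cap X^{ss}$ is the semistable locus of $X^\lambda$ for the identity component $G_\lambda^\circ$. One inclusion is clear. For the other, let $y\in X^\lambda$ be $G$-unstable. By Kempf \cite{Ke}, the stabilizer of $y$ lies in a parabolic subgroup, every maximal torus of which contains a cocharacter destabilizing $y$. One such torus contains the semisimple element $g_\lambda$, so $y$ is $G^\circ_\lambda$-unstable. Kirwan's theorem \cite{Ki} for the action of $G_\lambda^\circ$ on $X^\lambda$, followed by taking invariants of $G_\lambda/G_\lambda^\circ$, shows that $\res_\lambda$ is onto. This proves (1).

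By the Hilbert--Mumford criterion, every unstable point of $X^\lambda$ is moved by $G_\lambda^\circ$ into some $X_\xi$. Using the Weyl group of $G_\lambda^\circ$, we may assume that $X_\xi$ is $B_\lambda$-invariant. There are only finitely many distinct sets $X_\xi$. So for a finite set $\Xi_\lambda$ the representable map
\begin{equation}\label{e:cover}
\bigsqcup_{\xi\in\Xi_\lambda}[(X^\lambda\cap X_\xi)/B_\lambda]\longrightarrow[(X^\lambda\setminus X^{ss})/G_\lambda]
\end{equation}
is proper and surjective. We replace these stacks by finite-dimensional algebraic approximations.

Let $a\in\ker k_\lambda$. Then $\pi_\lambda a$ comes from the Borel--Moore homology of the unstable locus. The Hodge structure on $H^*_{G_\lambda}(X^\lambda)$ is pure, so by strictness $\pi_\lambda a$ comes from the lowest weight part. A proper surjective map is onto on lowest weight Borel--Moore homology; this follows from \cite[8.2.4 and 8.2.5]{De} by compactifying. Lift the class along \eqref{e:cover} and push it forward to $[X^\lambda/B_\lambda]$. We obtain classes $a_\xi$, supported on $X_\xi$, with $\pi_\lambda a=\sum\pi_\lambda a_\xi$. Then $a-\sum a_\xi\in\ker\pi_\lambda$, which proves (2).
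\end{proof}

\subsection{The leading term and the proof of Theorem A}

\begin{proposition}\label{p:leading}
The map $\kappa_\lambda$ equals $\res_\lambda$ plus terms with positive powers of $q$.
\end{proposition}

\begin{proof}
Every component of a scaled curve meets $C^\infty$. By (A1) and Lemma \ref{l:positive}, every component of a point of $\cN^\lambda$ has non-negative energy. Since $\tau$ involves only positive powers of $q$, it remains to compute the contribution of $\cN^\lambda_{0,0}$.

At a point of this stack there are no contracted components, by stability. Condition (A2) excludes leaves that do not contain $p$. So $C$ is a chain, and (A2) then forces it to be irreducible. The coarse curve with its vector field and the point $p$ is $(\bP^1,\partial_z,0)$, which has neither automorphisms nor deformations.

By Lemma \ref{l:positive}, the map factors through $B\Gamma\subset\cX_0$, where $\Gamma$ is the stabilizer of a point $y$. It is representable at $p$ and at $z_\infty$, and its monodromies there are mutually inverse. So $z_\infty$ has order $m$ and the curve is $[\bP^1/\mu_m]$. Pull-back along $[\bP^1/\mu_m]\to B\mu_m$ thus defines a morphism $\cX_0^\lambda\to\cN^\lambda_{0,0}$ which is bijective on points and on their automorphism groups. The tangent and obstruction spaces of $\cN^\lambda_{0,0}$ are
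\[
H^0(\bP^1,\cO\otimes T_y\cX_0)^{\mu_m}=T_y\cX_0^\lambda,\qquad H^1(\bP^1,\cO\otimes T_y\cX_0)^{\mu_m}=0 .
\]
So the morphism is an isomorphism, and the virtual class is the fundamental class. Under this isomorphism $\ev_p$ is the open inclusion in $[X^\lambda/G_\lambda]$. The map $\partial_\infty$, followed by inversion, is the rigidification of $\cX_0^\lambda$. Its degree $1/m$ cancels the factor $m$ in $\partial_{\infty!}$.
\end{proof}

Choose a set $\cV\subset\bar A$ of representatives for the $\tW$-orbits of vertices, with $0\in\cV$. Conjugacy classes of elements of finite order in $G$ correspond to $\tW$-orbits in $N_\Q$. So Lemma \ref{l:faces} gives $I\cX_0=\bigsqcup_{\lambda\in\cV}\cX_0^\lambda$. Put
\[
U=\bigoplus_{\lambda\in\cV}H_T^*(X^\lambda),\qquad
k=\bigoplus_{\lambda\in\cV} k_\lambda:U\to H^*_{CR}(\cX_0),\qquad
\Phi=\sum_{\lambda\in\cV}\Phi_\lambda:U_\Lambda\to QH_T(X).
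\]
Choose a complement $U'$ to $\ker k$ in $U$.

\begin{theorem}\label{t:surj}
The map $\Psi\Phi:U'_\Lambda\to QH_{CR}(\cX_0)$ is an isomorphism. In particular $D_\tau\kappa$ is surjective. The image of $\kappa$ contains $\kappa(\tau)+H^{\mathrm{even}}(I\cX_0)_{\ge c}$ for some $c>0$.
\end{theorem}

\begin{proof}
By Theorem \ref{t:comparison} and Proposition \ref{p:leading}, the map $\Psi\Phi$ equals $k$ plus terms with positive powers of $q$. By Lemma \ref{l:classical}(1), $k|_{U'}$ is an isomorphism of finite-dimensional spaces. So the determinant of $\Psi\Phi$ on $U'_\Lambda$ has non-zero constant term.

For the last claim, let $\sigma$ be a linear right inverse of $D_\tau\kappa$ on even classes. It lowers the order in $q$ by at most some $c_0\ge0$. Take $c>2c_0$. The Taylor coefficients of $\kappa$ at $\tau$ involve no negative powers of $q$. Hence
\[
Q(y)=\kappa(\tau+\sigma y)-\kappa(\tau)-y
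\]
preserves $H^{\mathrm{even}}(I\cX_0)_{\ge c}$ and raises the order of differences by at least $c-2c_0$. By the contraction principle, $\id+Q$ maps this set onto itself.
\end{proof}

The proof gives explicit preimages. If $k_\lambda(a)=\gamma$, then $D_\tau\kappa$ sends $\pi\Phi_\lambda(a)$ to $\gamma$ plus positive powers of $q$. This remains true if one keeps only the finitely many terms of $\pi\Phi_\lambda(a)$ with non-positive exponent. So $D_\tau\kappa$ is already surjective on the uncompleted tensor product $H_G^*(X)\otimes\Lambda$.

\section{The kernel of the quantum Kirwan map}\label{s:kernel}

\subsection{Proof of Theorem B}

Put $\cR=\sum_{x\in\tW}(x-\sgn(x))\,QH_T(X)$.

\begin{proposition}\label{p:anti}
For $x\in\tW$ we have $\Psi x=\sgn(x)\Psi$. That is, $\Psi$ vanishes on $\cR$.
\end{proposition}

\begin{proof}
The group $\tW$ is generated by the reflections in the walls of $A$ and by the stabilizer of $A$. Let $x$ be such a reflection, and let $\lambda\in\bar A$ be a rational point of its wall. By \eqref{e:equivariance}, Theorem \ref{t:comparison} and Lemma \ref{l:classical}(1),
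\[
\Psi x\Phi_\lambda=\Psi\Phi_\lambda\bar x=\kappa_\lambda\pi_\lambda\bar x=\sgn(x)\,\kappa_\lambda\pi_\lambda=\sgn(x)\,\Psi\Phi_\lambda .
\]
Since $\Phi_\lambda$ is invertible, $\Psi x=\sgn(x)\Psi$.

Now let $xA=A$, so that $\sgn(x)=1$. The point $\lambda=x(0)$ lies in $N\cap\bar A$, and so $\kappa_\lambda=D_\tau\kappa$. From $A-\lambda=\bar xA$ we get $R_\lambda^+=\bar xR_0^+$, and hence $\pi_\lambda\bar x=\pi$. Therefore $\Psi x=\Psi\Phi_\lambda\bar x=D_\tau\kappa\,\pi_\lambda\bar x=\Psi$.
\end{proof}

\begin{theorem}\label{t:kernel}
We have $\ker\Psi=\cR$. Consequently, for a basis $\xi_1,\dots,\xi_l$ of $N$,
\[
\ker D_\tau\kappa=\sum_{i=1}^l\pi\Big(\big(S^{\xi_i}-(-1)^{2\rho(\xi_i)}\big)QH_T(X)\Big).
\]
\end{theorem}

\begin{proof}
We show that, modulo $\cR$, a class in $\ker k$ can be traded for a class whose order in $q$ is higher by a fixed amount.

{\bf Step 1.} (Finitely many choices.) Choose a rational $\delta>0$ so small that, for all $\lambda\in\cV$ and $\xi\in\Xi_\lambda$, the vertex $\lambda$ lies in the closure of the face containing $\lambda'=\lambda-\delta\xi$. Let $Z$ be a connected component of one of these $X^{\lambda'}$. By Lemma \ref{l:faces}, the functions $\chi_j$, $j\in J(Z)$, differ by constants on the closed face of $\lambda'$. So they attain their minima on it at a common vertex $\nu_Z$. By Proposition \ref{p:energy}(2),
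\begin{equation}\label{e:noloss}
S_{\nu_Z,\lambda'}\big(H_T^*(Z)_{\ge0}\big)\subset H_T^*(X^{\nu_Z})_{\ge0}.
\end{equation}
Choose $x_Z\in\tW$ with $x_Z^{-1}\nu_Z\in\cV$. Let $\Sigma\subset\tW$ be the finite set consisting of all the $x_Z$ and all the groups $\tW_\lambda$, $\lambda\in\cV$. Choose $c$ with $\Phi(U_{\ge0})\subset H_T^*(X)_{\ge-c}$, and put
\[
\cR_0=\sum_{x\in\Sigma}\big(x-\sgn(x)\big)H_T^*(X)_{\ge-c}\ \subset\ \cR .
\]
Since $\Sigma$ is finite, $\cR_0$ contains every series $\sum q^{e_i}r_i$ with $r_i\in\cR_0$ and $0\le e_i\to\infty$.

{\bf Step 2.} (Gaining energy.) We claim that
\begin{equation}\label{e:gain}
\Phi(\ker k)\subset q^\delta\,\Phi(U_{\ge0})+\cR_0 .
\end{equation}
It suffices to check this on the classes of Lemma \ref{l:classical}(2), for each $\lambda\in\cV$. For $x\in\tW_\lambda$, formula \eqref{e:equivariance} gives
\[
\Phi_\lambda(\bar xa-\sgn(x)a)=(x-\sgn(x))\Phi_\lambda a\in\cR_0 .
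\]

Let $a\in H_T^*(X^\lambda)$ be supported on $X_\xi$, with $\xi\in\Xi_\lambda$, and put $\lambda'=\lambda-\delta\xi$. At each point of $X_\xi$ some $s_i$ with $\chi_i(\xi)\ge1$ does not vanish. By Proposition \ref{p:energy}(2), a stable section of $P_{\lambda',\lambda}(X)$ with $\ev_0\in X_\xi$ has energy at least $\delta$. So $\ev_0^*a$ vanishes on the stacks of smaller energy, and
\[
S_{\lambda',\lambda}(a)=q^\delta\sum_Za_Z,\qquad a_Z\in H_T^*(Z)_{\ge0}.
\]
By Proposition \ref{p:composition},
\[
\Phi_\lambda a=q^\delta\sum_Z\Phi_{\nu_Z}b_Z,\qquad b_Z=S_{\nu_Z,\lambda'}(a_Z).
\]
By \eqref{e:noloss}, the class $b_Z'=\bar x_Z^{-1}b_Z$ lies in the summand of $U_{\ge0}$ labelled by $x_Z^{-1}\nu_Z$. Finally \eqref{e:equivariance} gives
\[
\Phi_{\nu_Z}b_Z=x_Z\Phi\, b_Z'=\sgn(x_Z)\,\Phi\, b_Z'+\big(x_Z-\sgn(x_Z)\big)\Phi\, b'_Z\ \in\ \Phi(U_{\ge0})+\cR_0 .
\]
This proves \eqref{e:gain}.

{\bf Step 3.} (Iteration.) Split each coefficient of an element of $U_{\ge0}$ according to $U=U'\oplus\ker k$, apply \eqref{e:gain}, and sum the resulting series. We get
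\[
\Phi(U_{\ge0})\subset\Phi(U'_{\ge0})+\cR_0+q^\delta\,\Phi(U_{\ge0}).
\]
Apply this repeatedly to the last term. The remainders tend to zero and the other terms form convergent series, so $\Phi(U_{\ge0})\subset\Phi(U'_{\ge0})+\cR_0$. Since $0\in\cV$ and $\Phi_0=\id$, it follows that
\[
QH_T(X)=\Phi(U'_\Lambda)+\cR .
\]
The map $\Psi$ vanishes on $\cR$ by Proposition \ref{p:anti}, and $\Psi\Phi$ is injective on $U'_\Lambda$ by Theorem \ref{t:surj}. Hence $\ker\Psi=\cR$.

As $\pi$ is onto, $\ker D_\tau\kappa=\pi(\cR)$. The space $\cR$ is the sum of the images of $x-\sgn(x)$, where $x$ runs through any set of generators of $\tW$. Take $W$ and the $\xi_i$ as generators. The terms coming from $W$ are killed by $\pi$, and the formula follows.
\end{proof}

\subsection{Fano targets and an example}

\begin{corollary}\label{c:fano}
Suppose that $c_1^G(TX)=d\,c_1^G(L)$ with $d>0$, and take $\tau=0$. Then the surjectivity of $D_0\kappa$ and Theorem \ref{t:kernel} hold with finite sums in place of series in $q$, and also after setting $q=1$. The class $\kappa(0)$ is a combination of units of components of $I\cX_0$ of age less than one. If every twisted sector has age at least one, then $\star_{\kappa(0)}$ is the small orbifold quantum product.
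\end{corollary}

\begin{proof}
Give $q$ the degree $2d$. By Riemann--Roch, the stable sections of energy $e$ that define $S^\xi$ have virtual dimension $\dim X+de$. The stack $\cM_{n,e}$ has virtual dimension $n-1+\dim\cX_0+de-\iota$, where $\iota$ is the age at $z_\infty$. So $S^\xi$ and $D_0\kappa$ preserve degrees, where $\cX_0$ carries the Chen--Ruan grading, and $\kappa(0)$ has degree two.

Cohomological degrees are non-negative, so each homogeneous component of a series is a finite sum. Taking homogeneous components in the exact sequence
\[
QH_T(X)^{\oplus l}\longrightarrow QH_G(X)\longrightarrow QH_{CR}(\cX_0)\longrightarrow0
\]
gives an exact sequence of modules over the group ring $\C[q^\Q]$. It stays exact at $q=1$. The class $\kappa(0)$ involves only positive powers of $q$, so its coefficients are even classes of Chen--Ruan degree less than two. This gives the second claim. The last claim follows because a multiple of the unit of $\cX_0$ does not deform the quantum product.
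\end{proof}

\begin{example}
Let $X$ be a projective space, $L=\cO(1)$, $h=c_1^T(L)$ and $\tau=0$. The equivariant quantum cohomology has the single relation $\prod_j(h-\chi_j)=q$, and $S^\xi$ is multiplication by $\prod_j(h-\chi_j)^{\chi_j(\xi)}$; see \cite{McT,Ir1}. So the relations of Theorem \ref{t:kernel} are explicit.

Take $G=SL_2$ acting on binary forms of degree $2m-1$, $m\ge2$. Let $\sigma$ be the fundamental weight and put $F_\pm=\prod_k(h\pm k\sigma)^k$, where $k$ runs over $1,3,\dots,2m-1$. Then
\[
\big(QH_{CR}(\cX_0),\star_{\kappa(0)}\big)\cong\Lambda[h,\sigma^2]\Big/\Big(\prod_k(h^2-k^2\sigma^2)-q,\ \frac{F_+-F_-}{\sigma}\Big).
\]
By B\'ezout's theorem this ring has dimension $m(m^2-1)$. For cubics the dimension is six. In that case $\cX_0=B\Gamma$, where $\Gamma$ is the binary dihedral group of order twelve, which does have six conjugacy classes. The classical Kirwan map reaches only one of them.
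\end{example}

\section{Outlook}

We have worked with projective targets, where the quantum Kirwan map and the compactness of its moduli spaces are available. We do not treat general Hamiltonian manifolds or non-compact targets. Nor do we prove the strong form of the conjecture in \cite{GW}, which asks that $\kappa$ converge everywhere and be onto. Theorem A shows only that it is a submersion where the bulk parameter has positive order in $q$.

Each construction above has an analytic counterpart. The stack $\cN^\lambda$ corresponds to vortices on the punctured plane with holonomy $g_\lambda$ around the puncture, and $S_{\nu,\lambda}$ corresponds to Floer continuation. We therefore expect Theorem A to hold for compact Hamiltonian manifolds, once virtual cycles and a gluing formula are available for these moduli spaces. It would also be interesting to compare the vortices on cylindrical ends of \cite{CW} with those used here. Such a comparison, combined with Theorem A, should express their twisted insertions through insertions from $H_G^*(X)$.

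\end{document}
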